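\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Alt}{\mathrm{Alt}}

\begin{document}

\title[A non-amenable full group without free subgroups]{A minimal Cantor $\ZZ^2$-system whose full group\\ is non-amenable without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Elek and Monod showed that the topological full group of a free minimal Cantor $\ZZ^2$-action can fail to be amenable, by finding a free subgroup in it. We construct a free minimal $\ZZ^2$-subshift whose topological full group is non-amenable although it has no non-abelian free subgroup. The subshift has only $n^{2+o(1)}$ patterns of size $n\times n$, and the exponent~$2$ cannot be lowered. The construction also shows that $2$ is the critical complexity exponent for amenability of full groups of $\ZZ$-subshifts.
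\end{abstract}
\maketitle

\section{Introduction}
Given an action of a group on a Cantor space $X$, the homeomorphisms of $X$ that agree near every point with some element of the group form the \emph{topological full group} $[[X]]$. We are concerned with the case where $X$ is a $\ZZ^d$-subshift. Its size is then measured by the \emph{complexity} $p_X(n)$, the number of patterns that occur in $X$ on a cube of side $n$.

\medskip
For minimal $\ZZ$-actions, $[[X]]$ is amenable by a theorem of Juschenko and Monod~\cite{JM}. Elek and Monod~\cite{EM} ruled out an extension to $\ZZ^2$ by constructing a free minimal subshift whose full group contains a non-abelian free group. Sz\H{o}ke~\cite{Szoke} obtained such Cantor actions for every finitely generated group that is not virtually cyclic, Kerr and Tucker-Drob~\cite{KT} gave families of examples of positive entropy, and Ma~\cite{Ma} showed that the example of~\cite{EM} can have entropy zero. In all these works, non-amenability comes from a free subgroup. Sz\H{o}ke~\cite[\S1]{Szoke} left open whether a minimal action of a finitely generated group can have a non-amenable full group without one. Moreover, the example of~\cite{EM} displays every reduced word along some column, so its complexity is at least exponential. We show that neither a free subgroup nor a large complexity is needed.

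\begin{theorem}\label{main}
There is a free, minimal, uniquely ergodic $\ZZ^2$-subshift $X$ such that
\begin{enumerate}
\item[(i)] $[[X]]$ is not amenable;
\item[(ii)] $[[X]]$ has no non-abelian free subgroup;
\item[(iii)] $p_X(n)\leq n^2\exp\big(O(\sqrt{\log n})\big)$ as $n\to\infty$.
\end{enumerate}
\end{theorem}

The exponent in (iii) is optimal, since every free $\ZZ^2$-subshift satisfies $p_X(n)>n^2/2$ by a theorem of Cyr and Kra~\cite{CK}. We add three complements, which are justified in the last section.

\medskip\noindent
\textbf{1.} The rows of $X$ give a (non-minimal) $\ZZ$-subshift of complexity $n^{2+o(1)}$ with non-amenable full group. This determines the critical exponent in a question of Matte Bon~\cite[Question~1.6]{MB}, who noted that no example of entropy zero was known.

\smallskip\noindent
\textbf{2.} In dimension three, non-amenability occurs with no error term in the complexity: it holds for a free minimal $\ZZ^3$-subshift with $p_X(n)=O(n^3)$.

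\smallskip\noindent
\textbf{3.} For $X$ as in Theorem~\ref{main}, the derived subgroup of $[[X]]$ is a finitely generated, simple, sofic, non-amenable group without non-abelian free subgroups.

\section{Proof of the Theorem}
The rows of our subshift will be produced by iterating substitutions of length $r$, with $J$ substitutions to choose from at each step. The group acting at one scale will contain $rJ$ commuting copies of the group acting at the next scale, and a word of length $O(r)$ will apply a generator in all copies at once. When $rJ$ is much larger than $r^2$, this prevents the spectral gap from decaying. We begin with the inequality responsible for this.

\medskip
Fix a finite set $S$. A \emph{marked group} will mean a group $G$ with a generating family indexed by $S$ and consisting of elements of order at most two. We write $s$ for the generator with index $s$, and $|g|$ for the word length. Using the left regular representation, put
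\[
\mathcal E(f)=\frac14\sum_{s\in S}\|f-sf\|^2,\qquad
\lambda(G)=\inf\big\{\mathcal E(f): f\in\ell^2(G),\ \|f\|=1\big\}.
\]
Thus $\lambda(G)$ is the bottom of the spectrum of the sum of the projections $(1-s)/2$. By Kesten's criterion~\cite{Kesten2}, $G$ is amenable if and only if $\lambda(G)=0$.

The next lemma was suggested by Shalom's splitting theorem for the reduced cohomology of a product~\cite{Shalom}, but its proof is direct. A gain from averaging over disjoint copies also drives OpenAI's proof that Thompson's group $F$ is non-amenable (see~\cite{KL}); we use no result from that work.

\begin{lemma}\label{lem:gap}
Let $Q,G$ be marked groups and let $\varphi_1,\dots,\varphi_N\colon Q\to G$ be injective homomorphisms with pairwise commuting images. Suppose that
\[
|\varphi_\mu(s)|\leq L\qquad\text{and}\qquad|\varphi_1(s)\cdots\varphi_N(s)|\leq D
\]
for all $s\in S$ and all $\mu$. Then
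\[
N\lambda(Q)\leq 4|S|D^2\lambda(G)+8\big(|S|NL^2\lambda(G)\big)^2 .
\]
\end{lemma}

\begin{proof}
Consider on $\ell^2(G)$ the projections
\[
p_{\mu,s}=\frac{1-\varphi_\mu(s)}2,\qquad q_s=\frac{1-\varphi_1(s)\cdots\varphi_N(s)}2,
\]
and the positive operators $\Delta_\mu=\sum_s p_{\mu,s}$, $\Delta=\sum_\mu\Delta_\mu$ and $B=\sum_s q_s$. As a representation of $\varphi_\mu(Q)$, the space $\ell^2(G)$ is a multiple of the regular one. Hence $\Delta\geq N\lambda(Q)$.

For fixed $s$ the projections $p_{\mu,s}$ commute. Their sum $n_s$ has spectrum in $\{0,\dots,N\}$, and $q_s$ is obtained from $n_s$ by reduction modulo~$2$. Therefore
\[
0\leq n_s-q_s\leq n_s(n_s-1)=\sum_{\mu\neq\nu}p_{\mu,s}\,p_{\nu,s}.
\]
On the other hand, $\Delta^2=\sum_\mu\Delta_\mu^2+\sum_{\mu\ne\nu}\sum_{s,s'}p_{\mu,s}\,p_{\nu,s'}$, and every term of this sum is positive. It follows that
\begin{equation}\label{eq:op}
0\leq B\leq\Delta\qquad\text{and}\qquad \Delta-B\leq\Delta^2 .
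\end{equation}

Let $f$ be a unit vector. Since $\frac14\|f-gf\|^2\leq|g|^2\mathcal E(f)$ for all $g\in G$, we have
\[
\langle Bf,f\rangle\leq|S|D^2\mathcal E(f),\qquad \langle\Delta f,f\rangle\leq |S|NL^2\mathcal E(f).
\]
Take any $\delta>|S|NL^2\mathcal E(f)$, and let $f'$ be the image of $f$ under the spectral projection of $\Delta$ for the interval $[0,2\delta]$. Then $\|f-f'\|^2\leq1/2$, so $\|f'\|^2\geq 1/2$. The number $\alpha=\langle\Delta f',f'\rangle=\langle\Delta f,f'\rangle$ thus satisfies $\alpha\geq N\lambda(Q)/2$ and $\langle\Delta^2f',f'\rangle\leq2\delta\alpha$. The Cauchy--Schwarz inequality for the positive operators $B$ and $\Delta-B$, together with~\eqref{eq:op}, gives
\[
\alpha=\langle Bf,f'\rangle+\langle(\Delta-B)f,f'\rangle\leq\sqrt{\langle Bf,f\rangle\,\alpha}+\sqrt{\delta\cdot2\delta\alpha}.
\]
Hence $\alpha\leq2\langle Bf,f\rangle+4\delta^2$, and so $N\lambda(Q)\leq4|S|D^2\mathcal E(f)+8\delta^2$. Now take the infimum over $\delta$ and $f$.
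\end{proof}

\bigskip
We next define the groups to which the lemma will be applied. Let $\Omega=\{0,1,*\}^{\ZZ}$ and $I=\{0,1,2,3,4\}$. We view $(x,m,i)\in\Omega\times\ZZ\times I$ as a point at \emph{site} $m$ and on \emph{track} $i$ above the sequence $x$. For $v\in\ZZ^I$, for $\pi\in\Alt(I)$ and for $E\subseteq\Omega\times\ZZ$, define permutations of $\Omega\times\ZZ\times I$ by
\[
t_v(x,m,i)=(x,m+v_i,i),\qquad
\pi_E(x,m,i)=\begin{cases}(x,m,\pi i)&\text{if }(x,m)\in E,\\ (x,m,i)&\text{otherwise.}\end{cases}
\]
Write $e_i$ for the basis vectors of $\ZZ^I$, and $E_a=\{(x,m):x_m=a\}$ for a letter $a$. Let $S$ be the set of triples $s=(a,\tau,v)$, where $a$ is a letter, $\tau$ is an involution in $\Alt(I)$ and $v\in\{0,1\}^I$. We let $s$ act as the involution
\[
t_v\,\tau_{E_a}\,t_v^{-1}.
\]
For a non-empty subset $Y\subseteq\Omega$, denote by $G(Y)$ the marked group generated by the restrictions of these involutions to $Y\times\ZZ\times I$. It is a quotient of $G(\Omega)$. We abbreviate $\lambda(G(Y))$ to $\lambda(Y)$.

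The initial gap comes from the argument of van Douwen~\cite{vD}, in the form used in~\cite{EM}.

\begin{lemma}\label{lem:seed}
We have $\lambda(\Omega)>0$.
\end{lemma}

\begin{proof}
Let $\tau=(0\,1)(2\,3)$, $s_a=(a,\tau,e_0)$ and $s'_a=(a,\tau,0)$. Each of the three elements $g_a=s_as'_as_a$ is an involution. If consecutive letters of $x$ are always distinct and $x_m=a$, then $g_a(x,m,0)=(x,m+1,0)$. Given a reduced word $g_{a_\ell}\cdots g_{a_1}$ with $\ell\geq1$, choose such an $x$ with $x_0\cdots x_{\ell-1}=a_1\cdots a_\ell$. The word sends $(x,0,0)$ to $(x,\ell,0)$. So $G(\Omega)$ contains the free product of three groups of order two, which is non-amenable.
\end{proof}

For $r\geq8$ and $0\leq j<2^{r-4}$, let $u_j$ be the binary expansion of $j$, written with $r-4$ digits. Define a substitution of length $r$ by
\[
\sigma_{r,j}(a)=0\,{*}\,a\,1\,u_j .
\]
It acts on $\Omega$: the sequence $\sigma_{r,j}(x)$ carries the block $\sigma_{r,j}(x_m)$ on the sites $rm,\dots,rm+r-1$. The word $0{*}$ occurs in $\sigma_{r,j}(x)$ exactly at the beginnings of the blocks. We call it the \emph{marker}.

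\begin{lemma}\label{lem:step}
There is an absolute constant $C\geq1$ with the following property. Let $r\geq8$ and $1\leq J\leq2^{r-4}$, let $Y\subseteq\Omega$ be non-empty, and put $Y'=\bigcup_{j<J}\sigma_{r,j}(Y)$. Then
\[
\lambda(Y)\leq C\,\frac rJ\,\lambda(Y')+CJr^{13}\lambda(Y')^2 .
\]
\end{lemma}

\begin{proof}
We first bound the lengths of some elements of $G(\Omega)$. All implied constants are absolute.

\smallskip
(a) \emph{If $\sum_iv_i=0$, then $t_v\in G(\Omega)$ and $|t_v|=O(\|v\|)$.} Given $i\neq i'$, choose an involution $\tau\in\Alt(I)$ exchanging them and put $\bar\tau=\tau_{\Omega\times\ZZ}$. Both $t_{e_i}\bar\tau t_{e_i}^{-1}$ and $\bar\tau$ are products of three generators, one for each letter. Their product is $t_{e_i-e_{i'}}$, and (a) follows.

\smallskip
(b) \emph{Let $\tau\in\Alt(I)$ be an involution. There is a linear map $v\mapsto v'$ from $\ZZ^I$ to the vectors of sum zero such that $t_v\tau_Et_v^{-1}=t_{v'}\tau_Et_{v'}^{-1}$ for all $E$.} Indeed, $\tau$ fixes a track $i_0$, so $t_{e_{i_0}}$ commutes with every $\tau_E$. Take $v'=v-(\sum_i v_i)e_{i_0}$. In particular, the element $t=t_{(1,\dots,1)'}$ of $G(\Omega)$ has bounded length and satisfies
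\[
t^c\,\tau_E\,t^{-c}=\tau_{E+c},\qquad\text{where } E+c=\{(x,m+c):(x,m)\in E\}.
\]

\smallskip
(c) \emph{If $E$ is defined by at most $\ell$ conditions of the form $x_{m+c}=a$ with $|c|\leq\ell$, then $\pi_E\in G(\Omega)$ and $|\pi_E|=O(\ell^3)$ for all $\pi\in\Alt(I)$.} This is Barrington's commutator trick~\cite{Barrington}; compare also~\cite{Matui06}. For a single condition the length is $O(\ell)$ by (b), because involutions generate $\Alt(I)$. Every element of $\Alt(I)$ is a commutator, and $[\pi_E,\pi'_{E'}]=[\pi,\pi']_{E\cap E'}$. So doubling the number of conditions multiplies the bound by at most four, which proves~(c).

\smallskip
For $0\leq j<J$ and $0\leq c<r$, consider the injection
\[
(x,m,i)\longmapsto(\sigma_{r,j}(x),\,rm+c,\,i).
\]
The images of these injections partition $Y'\times\ZZ\times I$ into $N=rJ$ copies of $Y\times\ZZ\times I$. For $g\in G(Y)$, let $\varphi_{j,c}(g)$ act as $g$ on the copy $(j,c)$ and trivially on the others. This defines injective homomorphisms from $G(Y)$ to the symmetric group of $Y'\times\ZZ\times I$, with pairwise commuting images.

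Let $s=(a,\tau,v)$. The permutation $t_{rv}$ acts on each copy as $t_v$. Thanks to the marker, $\varphi_{j,c}(s)$ is therefore the restriction of $t_{rv}\tau_Et_{rv}^{-1}$, where
\[
E=\{(x,m): x_{m-c}\cdots x_{m-c+r-1}=\sigma_{r,j}(a)\}.
\]
By (a)--(c), it belongs to $G(Y')$ and has length $O(r^3)$.

To act on all copies at once, there is no need to read $u_j$. Put $E'=\{(x,m):x_mx_{m+1}x_{m+2}=0{*}a\}$, so that $\tau_{E'}$ has bounded length by (c). Then $\prod_{j,c}\varphi_{j,c}(s)$ is the restriction of
\[
t_{rv}\Big(\prod_{c=0}^{r-1}\tau_{E'+c}\Big)t_{rv}^{-1}=t_{rv'}\,(\tau_{E'}\,t)^r\,t^{-r}\,t_{rv'}^{-1},
\]
which has length $O(r)$. Apply Lemma~\ref{lem:gap} with $N=rJ$, $D=O(r)$ and $L=O(r^3)$, and divide by~$N$.
\end{proof}

\bigskip
We can now construct the subshift. Fix an integer $M\geq2^{15}C$. For $k\geq1$ put
\[
r_k=2^kM,\qquad J_k=Mr_k,\qquad R_k=r_1\cdots r_k,\qquad P_k=(2J_1)\cdots(2J_k)=(2M)^kR_k,
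\]
and let $R_0=P_0=1$. Note that $J_k\leq r_k^2\leq2^{r_k-4}$. We write $\sigma^{(k)}_j$ for $\sigma_{r_k,j}$.

Let $\omega=(j_k)_{k\geq1}$ with $0\leq j_k<J_k$, and put $h_k=2(R_0+\dots+R_{k-1})$. The sequence $\sigma^{(1)}_{j_1}\cdots\sigma^{(k)}_{j_k}(x)$ carries the letter $x_m$ at the site $h_k+R_km$. We call these sites the \emph{$k$-holes}. On the remaining sites the sequence is $R_k$-periodic and independent of $x$. The sets of $k$-holes decrease with $k$, and their intersection is empty because $h_k$ and $R_k-h_k$ both tend to infinity. Hence these sequences converge to some $x^\omega\in\Omega$. For each $k$ we have
\begin{equation}\label{eq:desub}
x^\omega=\sigma^{(1)}_{j_1}\cdots\sigma^{(k)}_{j_k}(x'),\qquad x'\in\sigma^{(k+1)}_{j_{k+1}}(\Omega),
\end{equation}
where $x'$ depends only on $j_{k+1},j_{k+2},\dots$ and contains all three letters.

To a height $y\in\ZZ$ we associate $\omega(y)=(j_k(y))_{k\geq 1}$ by
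\[
d_k(y)=\lfloor y/P_{k-1}\rfloor\bmod 2J_k,\qquad j_k(y)=\max\{0,\,d_k(y)-J_k\}.
\]
The tuple $(j_1(y),\dots,j_k(y))$ depends only on $y$ modulo $P_k$ and takes every possible value. The later terms of $\omega(y)$ depend only on $\lfloor y/P_k\rfloor$. The long runs on which $j_k$ vanishes will be used in the proof of~(ii). Define a configuration $\xi$ on $\ZZ^2$ by
\[
\xi(5m+i,\,y)=\big(x^{\omega(y)}_m,\,i\big)\qquad(m,y\in\ZZ,\ i\in I),
\]
and let $X$ be its orbit closure.

\begin{lemma}\label{lem:X}
The subshift $X$ is free, minimal and uniquely ergodic, and it satisfies~\textup{(iii)}. Moreover, if $n\leq R_k$, then $\xi$ shows at most $45R_k$ patterns on the squares of side $n$ whose bottom row has a prescribed height modulo $P_k$.
\end{lemma}

\begin{proof}
Outside the columns of the $k$-holes, $\xi$ is invariant under $5R_k\ZZ\times P_k\ZZ$. Any finite set avoids these columns for large $k$. So every pattern of $\xi$ recurs along a lattice, and $X$ is minimal. The columns in question have density $1/R_k$. Hence the frequencies of a given pattern in any two sufficiently large squares differ by $O(1/R_k)$. As $k$ is arbitrary, $X$ is uniquely ergodic.

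In a minimal action of an abelian group all points have the same stabilizer. For freeness it is thus enough to consider a period of $\xi$, which must have the form $(5m_0,y_0)$. The marker shows that $r_1$ divides $m_0$ and that $j_1(y+y_0)=j_1(y)$ for all $y$. Passing to the letters in the holes and repeating, we find that $R_k$ divides $m_0$ and that $y_0$ is a period of $j_k$, for every $k$. The set $\{y:j_k(y)=1\}$ is a single proper interval modulo $P_k$, so $P_k$ divides $y_0$. Therefore $m_0=y_0=0$. In particular, $X$ is infinite and minimal, hence a Cantor space.

A square of side $n\leq R_k$ meets the columns of at most one $k$-hole. Its position modulo $5R_k\ZZ\times P_k\ZZ$ determines its whole pattern, apart from the letters in that hole. By~\eqref{eq:desub}, the letter in the hole can change only at heights divisible by $P_k$. This happens at most once in the square, and at a known place. At most nine possibilities remain, which gives the bound $45R_k$.

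Finally, given $n\geq2$, choose $k$ with $R_{k-1}<n\leq R_k$. Then
\[
p_X(n)\leq45R_kP_k\leq45\,(2M)^k\,r_k^2\,n^2=n^2e^{O(k)}.
\]
Since $2^{k(k-1)/2}\leq R_{k-1}<n$, this proves (iii).
\end{proof}

We identify $z\in\ZZ^2$ with the translate of $\xi$ whose origin is at $z$. The orbit of $\xi$ is free and dense. Thus $[[X]]$ becomes the group of those permutations $g$ of $\ZZ^2$ for which the vectors $g^{\pm1}(z)-z$ are determined by the pattern of $\xi$ within some fixed distance of $z$.

\begin{proof}[Proof of Theorem~\ref{main}\textup{(i)}]
Let $Y_\infty=\{x^{\omega(y)}:y\in\ZZ\}$. Identifying each row of $\ZZ^2$ with $\{x^{\omega(y)}\}\times\ZZ\times I$ as in the definition of $\xi$, we get a faithful action of $G(Y_\infty)$ on $\ZZ^2$. It embeds $G(Y_\infty)$ in $[[X]]$. We claim that
\[
\lambda(Y_\infty)\geq\varepsilon,\qquad\text{where }\varepsilon=\big(2^{15}CMr_1^{14}\big)^{-1}.
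\]

For $K\geq1$, define $Y_{K,K}=\Omega$ and $Y_{k-1,K}=\bigcup_{j<J_k}\sigma^{(k)}_j(Y_{k,K})$ for $1\leq k\leq K$. Write $\lambda_k=\lambda(Y_{k,K})$. Lemma~\ref{lem:step} gives
\[
\lambda_k\leq\Big(\frac CM+CMr_k^{14}\lambda_{k-1}\Big)\lambda_{k-1}
\leq 2^{-15}\Big(1+2^{14(k-1)}\frac{\lambda_{k-1}}{\varepsilon}\Big)\lambda_{k-1}.
\]
If $\lambda_0\leq\varepsilon$, then by induction $\lambda_k\leq2^{-14k}\varepsilon$ for all $k\leq K$. But $\lambda_K=\lambda(\Omega)$ is positive by Lemma~\ref{lem:seed} and does not depend on $K$. Consequently $\lambda(Y_{0,K})>\varepsilon$ for all large $K$.

An interval of length at most $R_K$ contains at most one $K$-hole. Every tuple $(j_1,\dots,j_K)$ occurs in some row, and by~\eqref{eq:desub} all three letters occur in the $K$-holes of that row. So $Y_\infty$ and $Y_{0,K}$ have the same subwords of length at most $R_K$. Whether a product of $\ell$ given generators fixes $(x,m,i)$ depends only on $i$ and on $x_{m-\ell}\cdots x_{m+\ell}$. Hence $G(Y_\infty)$ and $G(Y_{0,K})$ have the same relations of length less than $R_K/2$. A finitely supported unit vector $f\in\ell^2(G(Y_\infty))$ can therefore be copied to $G(Y_{0,K})$, for $K$ large, without changing its norm or $\mathcal E(f)$. It follows that $\mathcal E(f)>\varepsilon$. Such vectors are dense in the unit sphere, and the claim follows.
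\end{proof}

\bigskip
It remains to exclude free subgroups. We give $\ZZ^2$ the supremum norm. The \emph{$n$-pattern at $z$} is the pattern of $\xi$ on $z+[-n,n]^2$, and $N(U,n)$ denotes the number of different $n$-patterns at the points of a set $U\subseteq\ZZ^2$. The following lemma is a local version of Matte Bon's counting argument~\cite{MB}. It uses the Carne--Varopoulos bound~\cite{Carne}: a Markov chain with symmetric transition matrix goes in $t$ steps from one state to another at graph distance $d$ with probability at most $2e^{-d^2/(2t)}$.

\begin{lemma}\label{lem:fix}
Let $F<[[X]]$ be free of rank two. There is $\kappa>0$ such that the following holds for all large $n$. For every $U\subseteq\ZZ^2$ with $N(U,n)\leq\kappa n^2/(\log n)^2$, there are two non-commuting elements of $F$ that fix $U$ pointwise and move no point of $\ZZ^2$ by more than $n$.
\end{lemma}

\begin{proof}
Fix a basis of $F$. Choose an integer $\rho\geq1$ such that the basis elements and their inverses move each $z$ by a vector of norm at most $\rho$, determined by the $\rho$-pattern at $z$. Let $g_t=s_t\cdots s_1$, where the $s_t$ are independent and uniformly distributed among these four elements. Assume $n\geq2\rho$ and put
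\[
T=\Big\lfloor\frac{n^2}{100\rho^2\log n}\Big\rfloor .
\]
Say that $z$ \emph{escapes} if $\|g_tz-z\|>n/2$ for some $t\leq T$. At the first such time, $g_tz$ is still within distance $n$ of $z$. The Markov chain $g_tz$ has a symmetric transition matrix, and so
\[
\PP(z\text{ escapes})\leq2T(2n+1)^2\exp\Big(-\frac{n^2}{8\rho^2T}\Big)=O(n^{-8}).
\]
Given $s_1,\dots,s_T$, the $n$-pattern at $z$ determines whether $z$ escapes. If $z$ does not escape, the pattern also determines $g_Tz-z$. There are $O(n^3)$ such patterns by (iii). Hence, for large $n$, the event that no point escapes has probability at least $1/2$.

Let $W\subseteq F$ be the set of values of $g_T$ on this event. The simple random walk on $F$ has spectral radius $\sqrt3/2$ by~\cite{Kesten1}, so each value has probability at most $(\sqrt3/2)^T$. Thus $|W|\geq\frac12(2/\sqrt3)^T$. On the other hand, the elements of $W$ have at most $(n+1)^{2N(U,n)}$ different restrictions to $U$. If $\kappa=10^{-4}\rho^{-2}$ and $n$ is large, some subset $W'\subseteq W$ with more than $4T+1$ elements therefore has a single restriction to $U$.

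Fix $g\in W'$. The elements of $g^{-1}W'$ fix $U$ pointwise, move each point by at most $n$, and have length at most $2T$ in $F$. If they all commuted, they would lie in a cyclic subgroup of $F$. But a cyclic subgroup has at most $4T+1$ elements of length at most $2T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\textup{(ii)}]
Suppose that $F<[[X]]$ is free of rank two. We apply Lemma~\ref{lem:fix} twice: first to confine a free subgroup to horizontal strips, and then to find a relation in that subgroup.

\smallskip
Let $k$ be large and $n=P_k/8$. Let $l$ be the integer with $R_{l-1}<2n+1\leq R_l$; then $l>k$. Let $U$ be the union of the rows whose height lies in $[n,3n)$ modulo $P_l$. The heights $y$ in a square of radius $n$ centred in $U$ all belong to a single translate of $[0,P_k/2)$ by a multiple of $P_l$. For these heights we have $j_k(y)=\dots=j_l(y)=0$, and the later terms of $\omega(y)$ do not depend on $y$. The corresponding sequences are thus
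\[
x^{\omega(y)}=\sigma^{(1)}_{j_1(y)}\cdots\sigma^{(k-1)}_{j_{k-1}(y)}\,\sigma^{(k)}_0\cdots\sigma^{(l-1)}_0(x'),
\]
with one and the same $x'\in\sigma^{(l)}_0(\Omega)$. So the pattern on the square is determined by its position modulo $5R_{l-1}\ZZ\times P_{k-1}\ZZ$ and by a subword of $x'$ of length $b=\lceil(2n+1)/R_{l-1}\rceil$. Note that $b\leq r_l$ and $bR_{l-1}\leq6n$.

The sequence $x'$ is made of blocks $0{*}a10\cdots0$. A subword of length $b$ consists of zeros unless it meets one of the groups ${*}a1$. In that case it has at most $b+2$ possible positions modulo $r_l$, and it contains at most one of the variable letters $a$. There are therefore at most $3(b+2)+1\leq10b$ possible subwords. We conclude that
\[
N(U,n)\leq5R_{l-1}P_{k-1}\cdot10b\leq300\,nP_{k-1}=1200\,n^2/J_k .
\]
Since $J_k\geq2^k$ whereas $\log n=O(k^2)$, Lemma~\ref{lem:fix} applies when $k$ is large enough. Fix such a~$k$.

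The two elements given by the lemma generate a free group $F'$ of rank two. They and their inverses fix $U$ pointwise and move points by at most $n$, so they cannot carry a point across one of the bands of $2n$ rows that make up $U$. Hence two points in the same $F'$-orbit differ in height by less than $P_l$.

\smallskip
Now let $K$ be large and $n'=R_K/4$. For $c\in\ZZ/P_K\ZZ$, let $V_c$ be the union of the $F'$-orbits that meet a row of height congruent to $c$. The heights of the points of $V_c$ fall into at most $2P_l$ classes modulo $P_K$. Lemma~\ref{lem:X} gives
\[
N(V_c,n')\leq2P_l\cdot45R_K=360\,P_l\,n'.
\]
As $P_l$ is fixed, we can choose $K$ so large that Lemma~\ref{lem:fix} applies to $F'$ and to every $V_c$. The kernel of the action of $F'$ on the invariant set $V_c$ is then a non-trivial normal subgroup of $F'$, for each~$c$.

In a non-abelian free group, two non-trivial normal subgroups cannot commute, so their intersection is non-trivial. Hence some non-trivial element of $F'$ lies in all of these finitely many kernels. Since the sets $V_c$ cover $\ZZ^2$, this element is the identity permutation. This contradiction completes the proof of Theorem~\ref{main}.
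\end{proof}

\section{Comments}
Matte Bon~\cite[Theorem~1.2]{MB} proved that if a $\ZZ$-subshift has no isolated periodic point and has complexity $o(n^2/(\log n)^2)$, then its full group has the Liouville property for all finitely supported symmetric measures, and hence is amenable. He asked how slowly the complexity can grow if the full group is to be non-Liouville, or non-amenable, or to contain a non-abelian free group. For the first two properties, the next proposition shows that his exponent is sharp.

\begin{proposition}
There is a Cantor $\ZZ$-subshift without periodic points, of complexity at most $n^2\exp(O(\sqrt{\log n}))$, whose topological full group is non-amenable.
\end{proposition}

\begin{proof}
Let $Z$ be the subshift generated by the rows of $\xi$. Then $p_Z\leq p_X$. For every $K$, the sequence of letters underlying a point of $Z$ is a translate of an element of the closed set $Y_{0,K}$. By the marker argument of Lemma~\ref{lem:X}, any period is divisible by $R_K$, and hence is zero. The rows of $\xi$ are recurrent and their translates are dense in $Z$, so $Z$ has no isolated point. Finally, the action of $G(Y_\infty)$ on the rows embeds this non-amenable group in $[[Z]]$.
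\end{proof}

We do not know whether a free minimal $\ZZ^2$-subshift of complexity $O(n^2)$ can have a non-amenable full group. In dimension three, the residues modulo $r$ already supply more than $r^2$ commuting copies, so a single substitution is enough. The result contrasts with the amenability of the full groups of products of odometers established in~\cite{EM}.

\begin{proposition}
There are three infinite minimal $\ZZ$-subshifts of linear complexity such that the product $\ZZ^3$-action has a non-amenable topological full group. This action is free and minimal, and its complexity is $O(n^3)$.
\end{proposition}

\begin{proof}
Replace $\Omega\times\ZZ\times I$ by $\Omega^3\times\ZZ^3\times I$. Take as generators the involutions $t_v\tau_{E_{d,a}}t_v^{-1}$, where $v\in(\{0,1\}^3)^I$, $d\in\{1,2,3\}$ and $E_{d,a}=\{(x,m):x^d_{m_d}=a\}$. The proof of Lemma~\ref{lem:seed}, carried out in the first coordinate, gives $\lambda(\Omega^3)>0$. Statements (a)--(c) in the proof of Lemma~\ref{lem:step} hold with the same proofs, with one element $t$ for each direction.

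Let $\sigma=\sigma_{r,0}$ act on $\Omega^3$ coordinatewise. For non-empty $Y\subseteq\Omega^3$, the residues $c\in\{0,\dots,r-1\}^3$ split $\sigma(Y)\times\ZZ^3\times I$ into $N=r^3$ copies of $Y\times\ZZ^3\times I$. To apply a generator on one copy, we test for $0{*}a$ in the coordinate $d$ and for the marker in the other two. These are seven conditions at distance at most $r$, so $L=O(r^3)$ by (c). To apply it on all copies, no condition on the other two coordinates is needed. The word $(\tau_{E'}t)^rt^{-r}$, formed in direction $d$, again gives $D=O(r)$. By Lemma~\ref{lem:gap}, there is an absolute constant $C'$ such that
\[
\lambda(Y)\leq\frac{C'}r\,\lambda(\sigma Y)+C'r^{15}\lambda(\sigma Y)^2 .
\]
Fix $r\geq\max\{8,4C'\}$ and put $\varepsilon'=(4C'r^{15})^{-1}$. Then $\lambda(\sigma Y)\leq\varepsilon'$ implies $\lambda(Y)\leq\lambda(\sigma Y)/2$. Hence $\lambda(\sigma^K\Omega^3)>\varepsilon'$ for large $K$.

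The sets $\sigma^K\Omega$ decrease to a single sequence $x$. As before, $x$ is uniformly recurrent and non-periodic. It has the same subwords of length $r^K$ as $\sigma^K\Omega$, and there are at most $3r^K$ of them. So its complexity is linear, and copying finitely supported vectors as in the proof of Theorem~\ref{main}(i) yields $\lambda(\{(x,x,x)\})\geq\varepsilon'$. For the first subshift, take the orbit closure of the sequence $5m+i\mapsto(x_m,i)$. For the other two, take the orbit closure of $x$. The full group of the product contains the non-amenable group $G(\{(x,x,x)\})$.
\end{proof}

We return to the subshift $X$ of Theorem~\ref{main} for the third comment. The derived subgroup of the full group of a free minimal $\ZZ^d$-subshift is simple~\cite{Matui12,Matui15} and finitely generated~\cite{CJN}. It is also sofic, as deduced in~\cite[\S3]{EM} from work of Elek and Szab\'o. For our $X$ it has no non-abelian free subgroup by~(ii), and it is non-amenable by~(i), because the corresponding quotient of $[[X]]$ is abelian.

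\end{document}
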